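\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{letterlemma}{Lemma}
\renewcommand{\theletterlemma}{\Alph{letterlemma}}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\widehat{\mathcal{D}}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\Tm}{\mathcal{T}_\mu}
\newcommand{\wT}{\widetilde{\mathcal{T}}_\mu}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Toeplitz operators and regular kernels]{Carleson measures and Toeplitz operators on complete Pick spaces and other spaces induced by regular kernels}
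\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $F$ be a power series with regular coefficients, and let $\HH$ be the Hilbert space with kernel $K(z,w)=F(\langle b(z),b(w)\rangle)$, where $b$ takes values in the unit ball of $\ell^2$. Bergman spaces induced by doubling weights, Besov--Sobolev spaces of the ball and all normalized complete Pick spaces are of this form. We prove that the Toeplitz operator $\Tm$ induced by a positive measure $\mu$ satisfies
$$
\|\Tm\|\asymp\sup_B\frac1{\mu(B)}\int_B\int_BK\,d\mu\,d\mu,
$$
where $B$ runs over the balls attached to the kernel. We also estimate from both sides its essential norm and its Schatten $p$-norms for $1<p<\infty$, and for $p>2$ we express the latter through the Berezin transform. No constant depends on $b$ or on the dimension. This describes the Carleson measures of every complete Pick space, and settles the range of $p$ left open in Luecking's theorem on Dirichlet type spaces.
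\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\B$ be the open unit ball of $\ell^2$. The unit ball $\B_n$ of $\C^n$, and in particular the disc $\D=\B_1$, are regarded as subsets of $\B$. A power series $F(\zeta)=\sum_{k=0}^\infty a_k\zeta^k$ with $a_0=1$ and $a_k>0$ will be called regular, written $F\in\R$, if there are $0<\alpha\le\beta<\infty$ and $C\ge1$ such that
\begin{equation}\label{regular}
\frac1C\left(\frac{l+1}{k+1}\right)^\alpha\le\frac{(l+1)a_l}{(k+1)a_k}\le C\left(\frac{l+1}{k+1}\right)^\beta,\quad 0\le k\le l.
\end{equation}
Given a measurable space $X$ and a measurable map $b:X\to\B$, let $\HH$ be the Hilbert space of functions on $X$ with reproducing kernel
$$
K(z,w)=F(\langle b(z),b(w)\rangle),\quad z,w\in X.
$$
There are three main examples.
\begin{enumerate}
\item[(a)] Let $\omega$ be a radial weight on $\D$ of total mass one in the class $\DD$, that is, $\int_r^1\omega\le C\int_{(1+r)/2}^1\omega$. Its moments $\omega_x=\int_0^1r^x\omega(r)\,dr$ decrease and satisfy $\omega_x\le C\omega_{2x}$, see \cite[Section~2]{PRS}. Hence the kernel of the Bergman space $A^2_\omega$, for which $a_k=1/(2\omega_{2k+1})$, is regular.
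\item[(b)] For $X=\B_n$, $b(z)=z$ and $F(\zeta)=(1-\zeta)^{-s}$ one gets the standard Bergman spaces if $s>n$, the Hardy space if $s=n$, and the Besov--Sobolev spaces if $0<s<n$. The case $s=1$ is the Drury--Arveson space.
\item[(c)] For $F(\zeta)=(1-\zeta)^{-1}$ and arbitrary $b$ one gets the normalized complete Pick spaces, by the theorem of Agler and McCarthy~\cite{AM}. Among them are the Dirichlet space and all Dirichlet spaces with a superharmonic weight~\cite{Sh}. Here the range of $b$ usually spans a space of infinite dimension.
\end{enumerate}

A positive measure $\mu$ on $X$ induces the Toeplitz operator
$$
\Tm(f)(z)=\int_Xf(w)K(z,w)\,d\mu(w).
$$
We say that $\Tm$ is bounded if $\mu$ is a Carleson measure for $\HH$, that is, if $Id:\HH\to L^2_\mu$ is bounded, and then $\Tm=Id^\star Id$. Since $1\in\HH$, only finite measures need to be considered. The Berezin transform is
$$
\wT(z)=\frac{1}{K(z,z)}\int_X|K(z,w)|^2\,d\mu(w).
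$$

For Bergman spaces, the size of $\Tm$ is governed by averages of $\mu$ over hyperbolic discs or Carleson squares. Luecking~\cite{Lu} proved this for the Schatten classes $\SSS_p$ and standard weights, and Pel\'aez and R\"atty\"a~\cite{PR} for all $\omega\in\DD$. Pel\'aez, R\"atty\"a and Sierra~\cite{PRS} described boundedness, compactness and membership in $\SSS_p$ through $\wT$ when $\omega$ is a regular weight. See \cite{DGWW,LLW} for later work on other weights and domains.

For smaller spaces the situation is different in two respects. First, $\wT$ no longer controls $\|\Tm\|$. The Carleson measures of Dirichlet type spaces were described by capacities in~\cite{St} and by testing conditions in~\cite{KS,ARS02}. Arcozzi, Rochberg and Sawyer~\cite{ARS08} treated the Drury--Arveson space, and Tchoundja~\cite{Tc} and Volberg and Wick~\cite{VW} the remaining spaces in (b). The constants in these theorems depend on $n$, so they do not pass to the infinite dimensional ball that is needed in (c). Second, for $F(\zeta)=(1-\zeta)^{-s}$ on $\D$ with $0<s<1$, Luecking's theorem requires $p(1-s)<1$, and \cite{PR} has the corresponding restriction. Pau and Pel\'aez~\cite{PP} went beyond it in their study of integration operators, but still in a bounded range of $p$.

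The purpose of this paper is to solve both problems for all regular kernels, with constants that depend neither on $X$ nor on $b$. We write
$$
d(z,w)=|1-\langle b(z),b(w)\rangle|,\qquad B(z,r)=\{w\in X:d(z,w)<r\},
$$
and call $B(z,r)$ the ball of center $z\in X$ and radius $r>0$. On the disc, the non-empty balls are essentially the Carleson squares. The energy of $f\in L^1_\mu$ is
\begin{equation}\label{energy}
\E(f)=\sum_{k=0}^\infty a_k\int_X\int_X\langle b(z),b(w)\rangle^kf(w)\overline{f(z)}\,d\mu(w)\,d\mu(z)\in[0,\infty].
\end{equation}
All terms of this series are nonnegative. We write $\E(B)=\E(\chi_B)$, which equals $\int_B\int_BK\,d\mu\,d\mu$ whenever that integral converges absolutely. For $0<\delta\le\infty$, set
$$
\tau(\delta)=\sup\left\{\frac{\E(B)}{\mu(B)}:\ B=B(z,r),\ r\le\delta,\ \mu(B)>0\right\},
$$
with $\sup\emptyset=0$.

\begin{theorem}\label{th:bounded}
Let $F\in\R$ and let $\mu$ be a finite positive measure on $X$. Then the following statements are equivalent:
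\begin{enumerate}
\item[\rm(i)] $\Tm$ is bounded on $\HH$;
\item[\rm(ii)] there is $C>0$ such that $\mu(\{|g|>t\})\le Ct^{-2}\|g\|_\HH^2$ for all $g\in\HH$ and $t>0$;
\item[\rm(iii)] there is $C>0$ such that $\E(B)\le C\mu(B)$ for all balls $B$.
\end{enumerate}
Moreover, in this case the norm and the essential norm satisfy
$$
\|\Tm\|\asymp\tau(\infty),\qquad\|\Tm\|_e\asymp\lim_{\delta\to0^+}\tau(\delta),
$$
where the constants of comparison depend only on those in \eqref{regular}. In particular, $\Tm$ is compact if and only if $\tau(\delta)\to0$ as $\delta\to0^+$.
\end{theorem}

This is a $T(1)$ theorem on a space which need not be geometrically doubling: the number of balls needed to cover a ball of twice their radius is not controlled. The non-homogeneous theorems of \cite{VW,HM} rest on random dyadic cubes and need such a control. We use no cubes. As in the $T(1)$ theorem for square functions~\cite{CJ}, an almost orthogonality argument first replaces a function by its local averages. The paraproduct estimate is then replaced by a comparison principle for positive definite kernels, Lemma~\ref{le:comparison}. It allows us to majorize these averages by bump functions whose supports may overlap arbitrarily. The bumps are selected by the covering argument for the maximal function with enlarged denominator of Nazarov, Treil and Volberg~\cite{NTV}.

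To state the result on Schatten classes, write $A(r)=F(1-r)$ for $0<r\le1$ and $A(r)=1$ for $r\ge1$. The norm of $\SSS_p$ is denoted by $|\cdot|_p$.

\begin{theorem}\label{th:schatten}
Let $1<p<\infty$, $F\in\R$ and let $\mu$ be a finite positive measure on $X$. Then $\Tm\in\SSS_p(\HH)$ if and only if
$$
W_p(\mu)=\int_X\int_0^4A(r)^p\,\mu(B(z,r))^{p-1}\,\frac{dr}{r}\,d\mu(z)<\infty.
$$
Moreover, $|\Tm|_p^p\asymp W_p(\mu)$, where the constants depend only on $p$ and on those in \eqref{regular}.
\end{theorem}

Thus the oscillation of the kernel, which is decisive in Theorem~\ref{th:bounded}, plays no role for finite $p$. The upper estimate uses the splitting method of Cwikel~\cite{Cw}. For $p>2$ it is related to the kernel criteria of Russo~\cite{Russo} and of Janson and Wolff~\cite{JW}. The lower estimate rests on a packing lemma valid in every dimension. For $p=1$ one simply has $|\Tm|_1=\int_XK(z,z)\,d\mu(z)$. The range $0<p<1$ is not treated in this paper.

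Although the Berezin transform does not detect boundedness, it does detect each class $\SSS_p$ with $2<p<\infty$. Here we need the pointwise bound
\begin{equation}\label{pointwise}
|F(\zeta)|\le CA(|1-\zeta|),\quad\zeta\in\D.
\end{equation}
It is evident in the examples (b) and (c), and we verify it for (a) in Section~\ref{sec4}.

\begin{theorem}\label{th:berezin}
Let $2<p<\infty$, and let $F\in\R$ satisfy \eqref{pointwise}. Let $X$ be $\B_n$ or $\B$, let $b(z)=z$, and let $\mu$ be a finite positive Borel measure on $X$. Then
$$
|\Tm|_p^p\asymp\int_X\int_0^{\frac{1+|z|}{2}}\wT(tz)^{p-1}\,\frac{F(t)}{1-t}\,dt\,d\mu(z),
$$
in the sense that both sides are finite simultaneously. The constants depend only on $p$ and on those in \eqref{regular} and \eqref{pointwise}.
\end{theorem}

In particular this applies to $A^2_\omega$ for every $\omega\in\DD$. The Berezin transform criterion of \cite{PRS} was shown there to fail in that generality.

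For complete Pick spaces the map $b$ can be removed from the statements.

\begin{corollary}\label{co:pick}
Let $\HH$ be a normalized complete Pick space as in {\rm(c)}, let $\mu$ be a finite positive measure, and write $B_t(z)=\{w:|K(z,w)|>t\}$. Then
$$
\|\Tm\|\asymp\sup_{z\in X,\ t>0}\frac{1}{\mu(B_t(z))}\int_{B_t(z)}\int_{B_t(z)}\Real K\,d\mu\,d\mu
$$
with absolute constants, sets of measure zero being omitted. For $1<p<\infty$,
$$
|\Tm|_p^p\asymp\int_X\int_0^\infty\big(t\,\mu(B_t(z))\big)^{p-1}\,dt\,d\mu(z)
$$
with constants depending only on $p$.
\end{corollary}

A kernel that differs from a normalized one by a factor $h(z)\overline{h(w)}$ is covered by passing to $|h|^2\mu$. To our knowledge neither estimate was known for general complete Pick spaces. The real part of the kernel was brought into this problem in~\cite{ARS08}. By \cite{AHMR}, a sequence $\{z_i\}$ is interpolating for the multipliers of $\HH$ if and only if it is weakly separated and $\sum_iK(z_i,z_i)^{-1}\delta_{z_i}$ is a Carleson measure. Corollary~\ref{co:pick} turns the second condition into an explicit family of inequalities between positive sums.

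Finally, for $s\ge0$ let $\mathcal D_s$ be the space of analytic functions in $\D$ with norm given by $|f(0)|^2+\int_\D|f'(z)|^2(1-|z|^2)^s\,dA(z)$, where $dA$ is normalized area measure. For an arc $I$ of normalized length $|I|$, let $S(I)=\{re^{i\theta}:e^{i\theta}\in I,\ 1-|I|\le r<1\}$. The integration operator with analytic symbol $g$ is $T_g(f)(z)=\int_0^zf(\zeta)g'(\zeta)\,d\zeta$.

\begin{corollary}\label{co:dirichlet}
Let $1<p<\infty$ and $s\ge0$, and let $\mu$ be a positive Borel measure on $\D$. Then $\Tm\in\SSS_p(\mathcal D_s)$ if and only if
$$
\sum_I\left(\frac{\mu(S(I))}{|I|^s}\right)^p<\infty\quad(s>0),\qquad
\sum_I\mu(S(I))^p\left(\log\frac{e}{|I|}\right)^{p-1}<\infty\quad(s=0),
$$
where $I$ runs over the dyadic arcs. Further, $T_g\in\SSS_{2p}(\mathcal D_s)$ if and only if this holds for $d\mu=|g'(z)|^2(1-|z|^2)^s\,dA(z)$.
\end{corollary}

Section~\ref{sec2} contains the kernel estimates. Theorem~\ref{th:bounded} is proved in Section~\ref{sec3}, Theorems~\ref{th:schatten} and~\ref{th:berezin} in Section~\ref{sec4}, and the corollaries in Section~\ref{sec5}.

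\section{Pointwise and norm estimates of regular kernels}\label{sec2}

From now on $\mu$ is finite and not zero. We abbreviate $\langle b(z),b(w)\rangle$ to $\langle z,w\rangle$ and $\|b(z)\|$ to $|z|$. Norms and inner products of functions are those of $L^2_\mu$ unless indicated. The implicit constants depend only on the data listed in the theorem being proved.

The first lemma is \cite[Proposition~5.1.2]{Rudin}. It involves three vectors only, so it holds in every dimension.

\begin{letterlemma}\label{le:triangle}
For all $z,w,u\in X$ we have $\sqrt{d(z,w)}\le\sqrt{d(z,u)}+\sqrt{d(u,w)}$.
\end{letterlemma}

Hence $d<4r$ between two points of a ball of radius $r$, and also between the centers of two intersecting balls of radii at most $r$. We also have
\begin{equation}\label{dbasic}
1-|z|\le d(z,w)<2,\qquad\|b(z)-b(w)\|^2\le2d(z,w).
\end{equation}
A ball may be empty or may miss its own center; this will cause no difficulty.

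We first transfer the problem to $L^2_\mu$.

\begin{lemma}\label{le:duality}
For each $f\in L^1_\mu$,
\begin{equation}\label{dual}
\E(f)^{1/2}=\sup_{g\in\mathcal P}\left|\int_Xg\overline f\,d\mu\right|,
\end{equation}
where $\mathcal P$ is a fixed dense subset of the unit ball of $\HH$ consisting of bounded functions. The operator $\Tm$ is bounded if and only if $\E$ is the quadratic form of a bounded operator $\K$ on $L^2_\mu$. In that case $\Tm$ and $\K$ have the same norm, essential norm and non-zero singular values.
\end{lemma}

\begin{proof}
Let $\Phi(z)=(\sqrt{a_k}\,b(z)^{\otimes k})_{k\ge0}\in\bigoplus_k(\ell^2)^{\otimes k}$, so that $\langle\Phi(z),\Phi(w)\rangle=K(z,w)$. Then $\HH$ consists of the functions $g_h=\langle\Phi(\cdot),h\rangle$, with the quotient norm. Let $\mathcal P$ consist of those $g_h$ for which $\|h\|\le1$ and $h$ has finitely many non-zero components. Since
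$$
\E(f)=\sum_{k=0}^\infty a_k\left\|\int_X\overline{f(z)}\,b(z)^{\otimes k}\,d\mu(z)\right\|^2,
$$
we obtain \eqref{dual}. Therefore $\E$ is bounded on $L^2_\mu$ if and only if $\mathcal P$ is bounded in $L^2_\mu$. By Fatou's lemma this means that $Id:\HH\to L^2_\mu$ is bounded. Then $\K=Id\,Id^\star$, whereas $\Tm=Id^\star Id$.
\end{proof}

Next we split the kernel into positive definite pieces, each living at one scale. Write $A_j=A(2^{-j})$ for $j\ge-1$. Grouping the series of $F$ dyadically and using \eqref{regular} gives $A_j\asymp2^ja_{2^j}$ for $j\ge0$, and hence
\begin{equation}\label{Aj}
2^{\alpha(k-j)}\lesssim\frac{A_k}{A_j}\lesssim2^{\beta(k-j)},\quad-1\le j\le k.
\end{equation}
Fix an integer $M>\beta+1$, and define
$$
K_j(z,w)=\frac{A_j}{\big(1+2^j(1-\langle z,w\rangle)\big)^M},\qquad L_j=|K_j|,\qquad j\ge0.
$$
Let $\K_j$ be the integral operator on $L^2_\mu$ with kernel $K_j$, and set
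$$
m_j(z)=\int_XL_j(z,w)\,d\mu(w).
$$
Each $m_j$ is bounded and bounded away from zero.

\begin{lemma}\label{le:pieces}
The following statements hold.
\begin{enumerate}
\item[\rm(i)] Each $\K_j$ is a positive operator, $\tr(\chi_E\K_j\chi_E)\le A_j\mu(E)$ for measurable $E$, and
$$
\E(f)\asymp\sum_{j=0}^\infty\langle\K_jf,f\rangle,\quad f\in L^2_\mu.
$$
\item[\rm(ii)] $L_j\le A_j$ and $L_j\asymp A_j(1+2^jd)^{-M}$.
\item[\rm(iii)] There is $c_1\in(0,1)$, depending only on $M$, such that $\Real K_j(z,w)\ge A_j/2$ whenever $2^jd(z,w)\le c_1$.
\item[\rm(iv)] For all $z,w,u\in X$,
$$
|K_j(z,u)-K_j(w,u)|\lesssim\big(2^jd(z,w)\big)^{1/2}\big(L_j(z,u)+L_j(w,u)\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Statements (ii) and (iii) are immediate, because $\Real(1-\langle z,w\rangle)\ge0$.

The coefficient of $\zeta^k$ in $A_j(1+2^j(1-\zeta))^{-M}$ is
$$
A_j\binom{k+M-1}{k}(1+2^j)^{-M}(1+2^{-j})^{-k}\asymp\frac{A_j}{k+1}\left(\frac{k+1}{2^j}\right)^M(1+2^{-j})^{-k}.
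$$
It is positive, so $K_j$ factors through a Hilbert space as in the proof of Lemma~\ref{le:duality}. Thus $\K_j\ge0$ and $\tr(\chi_E\K_j\chi_E)=\int_EK_j(z,z)\,d\mu(z)\le A_j\mu(E)$. Further, $e^{-k2^{-j}}\le(1+2^{-j})^{-k}\le e^{-k2^{-j-1}}$ and $M>\beta$. By \eqref{Aj}, the sum of these coefficients over $j$ is therefore comparable to the term with $2^j\asymp k+1$, that is, to $a_k$. Since the terms of \eqref{energy} are nonnegative, (i) follows.

In (iv) we may assume $2^jd(z,w)\le1$. Write
$$
\langle z,u\rangle-\langle w,u\rangle=\langle b(z)-b(w),b(u)-b(z)\rangle+\langle b(z)-b(w),b(z)\rangle.
$$
By \eqref{dbasic}, this has modulus at most $2\sqrt{d(z,w)d(z,u)}+3d(z,w)$. Put $P=1+2^j(1-\langle z,u\rangle)$ and $P'=1+2^j(1-\langle w,u\rangle)$. Then $|P-P'|\lesssim(2^jd(z,w))^{1/2}|P|$, and $|P|\asymp|P'|$ by Lemma~\ref{le:triangle}. Hence $|P^{-M}-P'^{-M}|\lesssim(2^jd(z,w))^{1/2}|P|^{-M}$, as claimed.
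\end{proof}

The last lemma of this section shows that the testing condition limits the growth of $\mu$.

\begin{lemma}\label{le:growth}
Let $J\ge0$ and $-1\le l_0\le J$ be integers, let $\delta=2^{-l_0}$, and put
\begin{equation}\label{kappa}
\kappa=\tau(9\delta)+\mu(X)A_J(2^J\delta)^{1-M}.
\end{equation}
Then
\begin{equation}\label{moment}
\int_X\big(1+2^jd(z,w)\big)L_j(z,w)\,d\mu(w)\lesssim\kappa,\quad z\in X,\quad j\ge J.
\end{equation}
\end{lemma}

\begin{proof}
We first show that $A(r)\mu(B)\lesssim\tau(\delta)$ for each ball $B$ of radius $r\le\delta$. If $4r\le c_1$, take the largest $i\ge0$ with $2^{i+2}r\le c_1$. Lemma~\ref{le:pieces}(i) and (iii) give
$$
\E(B)\gtrsim\langle\K_i\chi_B,\chi_B\rangle\ge\tfrac12A_i\mu(B)^2\asymp A(r)\mu(B)^2.
$$
If $4r>c_1$, then $A(r)\asymp1$, and the first term of \eqref{energy} gives $\E(B)\ge\mu(B)^2$. In both cases the claim follows.

Now split $X$ according to the size of $d(z,\cdot)$. By Lemma~\ref{le:pieces}(ii), the integral in \eqref{moment} is at most a constant times
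$$
A_j\sum_{l=l_0}^j2^{(1-M)(j-l)}\mu(B(z,2^{-l}))+\mu(X)A_j(2^j\delta)^{1-M}.
$$
By the claim, \eqref{Aj} and $M-1>\beta$, this is $\lesssim\kappa$.
\end{proof}

\section{Bounded and compact Toeplitz operators}\label{sec3}

Throughout this section $J$, $l_0$, $\delta$ and $\kappa$ are as in Lemma~\ref{le:growth}, we assume $\kappa<\infty$, and the indices $j,k$ are at least $J$. In particular $m_j\lesssim\kappa$.

Let $\nabla_j$ be the operator from $L^2_\mu$ to $L^2(L_j\,d\mu\,d\mu)$ given by $\nabla_jf(z,w)=f(z)-f(w)$. Define
$$
D_j(f)=\|\nabla_jf\|^2=\int_X\int_X|f(z)-f(w)|^2L_j(z,w)\,d\mu(w)\,d\mu(z)
$$
and
$$
S_jf(z)=\frac1{m_j(z)}\int_Xf(w)L_j(z,w)\,d\mu(w).
$$
The symmetry of $L_j$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{el1}
\langle\K_jf,f\rangle\le\int_X|f|^2m_j\,d\mu,\qquad D_j(f)\le4\int_X|f|^2m_j\,d\mu,
\end{equation}
and
\begin{equation}\label{el2}
\int_X|S_jf|^2m_j\,d\mu\le\int_X|f|^2m_j\,d\mu,\qquad\int_X|f-S_jf|^2m_j\,d\mu\le D_j(f).
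\end{equation}

We begin with a square function estimate for the averages $S_jf$.

\begin{lemma}\label{le:square}
For all $f\in L^2_\mu$,
$$
\sum_{j\ge J}D_j(S_jf)+\sum_{j\ge J}\langle\K_j(f-S_jf),f-S_jf\rangle\lesssim\kappa\|f\|^2.
$$
\end{lemma}

\begin{proof}
Let either $V_j=\nabla_jS_j$ for all $j$, or $V_j=\K_j^{1/2}(I-S_j)$ for all $j$. We must show that $\sum_j\|V_jf\|^2\lesssim\kappa\|f\|^2$. In both cases \eqref{el1} and \eqref{el2} yield
\begin{equation}\label{Va}
\|V_jf\|\lesssim\|\nabla_jf\|;
\end{equation}
in the first case write $S_jf=f-(f-S_jf)$. We claim that also
\begin{equation}\label{Vb}
\|\nabla_kV_j^\star\|\lesssim\kappa\,2^{-(k-j)/4},\quad k\ge j.
\end{equation}

Let $Q_j=(m_j^{1/2}S_j)^\star$. Its kernel is $L_j(z,u)m_j(u)^{-1/2}$, and $\|Q_j\|^2\lesssim\kappa$ by \eqref{el2}. Let $R$ be either $Q_j$ or $\K_jm_j^{-1/2}$. Lemma~\ref{le:pieces}(iv) holds for $L_j$ in place of $K_j$ as well, and so
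$$
|Rh(z)-Rh(w)|\lesssim\big(2^jd(z,w)\big)^{1/2}\big(Q_j(|h|)(z)+Q_j(|h|)(w)\big).
$$
Square this, integrate against $L_k\,d\mu\,d\mu$, and apply \eqref{moment} with $k$ in place of $j$. The result is $D_k(Rh)\lesssim2^{j-k}\kappa\|Q_j(|h|)\|^2$, whence
\begin{equation}\label{R}
\|\nabla_kR\|\lesssim\kappa\,2^{-(k-j)/2}.
\end{equation}
Since $\|\nabla_k\|^2\lesssim\kappa$, it follows that
\begin{equation}\label{root}
\|\nabla_k\K_j^{1/2}\|^2=\|\nabla_k\K_j\nabla_k^\star\|
\le\|\nabla_k\K_jm_j^{-1/2}\|\,\|m_j^{1/2}\|_{L^\infty}\|\nabla_k\|\lesssim\kappa^22^{-(k-j)/2}.
\end{equation}
In the two cases we have, respectively,
$$
V_j^\star=Q_j(\nabla_jm_j^{-1/2})^\star,\qquad V_j^\star=\K_j^{1/2}-Q_j(\K_j^{1/2}m_j^{-1/2})^\star.
$$
The operators in parentheses have norm at most $2$ by \eqref{el1}. Thus \eqref{Vb} follows from \eqref{R} and \eqref{root}.

By \eqref{Va} and \eqref{Vb}, $\|V_kV_j^\star\|\lesssim\kappa2^{-|k-j|/4}$ for $k\ge j$, and by taking adjoints for all $j,k$. Schur's test shows that the finite sections of the operator matrix $(V_kV_j^\star)$ have norm $\lesssim\kappa$. This is the desired estimate.
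\end{proof}

Since $K_j$ oscillates, $\langle\K_ju,u\rangle$ is not monotone in $u\ge0$. The next lemma says that it is monotone up to errors of the form $D_j$. It starts from an identity of the type used in localization formulas for Schr\"odinger operators.

\begin{lemma}\label{le:comparison}
Let $u,\psi_1,\psi_2,\dots$ be nonnegative functions with $\sum_i\|\psi_i\|^2<\infty$ and $4u^2\le\sum_i\psi_i^2$. Then
$$
\langle\K_ju,u\rangle\le\sum_i\langle\K_j\psi_i,\psi_i\rangle+C\Big(D_j(u)+\sum_iD_j(\psi_i)\Big),
$$
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $g_j(z)=\int_X\Real K_j(z,w)\,d\mu(w)$, which is a bounded function. For real $\phi\in L^2_\mu$,
$$
\langle\K_j\phi,\phi\rangle=\int_X\phi^2g_j\,d\mu-\frac12\int_X\int_X(\phi(z)-\phi(w))^2\Real K_j(z,w)\,d\mu(w)\,d\mu(z),
$$
and the last term has modulus at most $\frac12D_j(\phi)$. Put $H=(\sum_i\psi_i^2)^{1/2}$ and $v=(H^2-u^2)^{1/2}$. Since $u^2+v^2=\sum_i\psi_i^2$, the terms containing $g_j$ cancel, and we get
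$$
\langle\K_ju,u\rangle+\langle\K_jv,v\rangle\le\sum_i\langle\K_j\psi_i,\psi_i\rangle+\frac12\Big(D_j(u)+D_j(v)+\sum_iD_j(\psi_i)\Big).
$$
The term $\langle\K_jv,v\rangle$ is nonnegative and may be dropped. The function $(x,y)\mapsto\sqrt{x^2-y^2}$ is Lipschitz on the convex cone $0\le2y\le x$, so $D_j(v)\lesssim D_j(H)+D_j(u)$. Finally, $D_j(H)\le\sum_iD_j(\psi_i)$ by the triangle inequality in $\ell^2$.
\end{proof}

We can now prove the main estimate.

\begin{proposition}\label{pr:main}
For all $f\in L^2_\mu$ we have $\sum_{j\ge J}\langle\K_jf,f\rangle\lesssim\kappa\|f\|^2$.
\end{proposition}

\begin{proof}
The left-hand side is a nonnegative quadratic form, so we may assume $f\ge0$. Let $u_j=S_jf$. By Lemma~\ref{le:square} it suffices to prove
\begin{equation}\label{goal}
\sum_{j\ge J}\langle\K_ju_j,u_j\rangle\lesssim\kappa\|f\|^2.
\end{equation}

Write $u_j=u_j'+v_j$, where $u_j'(z)$ and $v_j(z)$ are the contributions of $B(z,\delta)$ and of its complement to the integral defining $S_jf(z)$. By the Cauchy--Schwarz inequality and Lemma~\ref{le:pieces}(ii), $v_j^2m_j\lesssim A_j(2^j\delta)^{-M}\|f\|^2$. Hence \eqref{el1}, \eqref{Aj} and \eqref{kappa} give
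\begin{equation}\label{far}
\sum_{j\ge J}\big(\langle\K_jv_j,v_j\rangle+D_j(v_j)\big)\lesssim\kappa\|f\|^2.
\end{equation}

For a ball $B=B(z_B,r_B)$, write $9B=B(z_B,9r_B)$. Lemma~\ref{le:pieces}(ii) implies
$$
m_j(z)u_j'(z)\lesssim A_j\sum_{l=l_0}^j2^{-M(j-l)}\int_{B(z,2^{-l})}f\,d\mu
$$
and
$$
m_j(z)\gtrsim A_j\sum_{l=l_0}^j2^{-M(j-l)}\mu\big(B(z,9\cdot2^{-l})\big).
$$
Consequently there is a constant $c_0>0$ with the following property. If $q\in\Z$ and $u_j'(z)>2^q$, then for some $l_0\le l\le j$ the ball $B=B(z,2^{-l})$ satisfies
\begin{equation}\label{heavy}
\int_Bf\,d\mu>c_02^q\mu(9B).
\end{equation}

Fix $q$, and consider all balls that satisfy \eqref{heavy} and have radius $2^{-l}$ for some $l\ge l_0$. For $l=l_0,l_0+1,\dots$ in turn, select a maximal collection of such balls of radius $2^{-l}$ that are disjoint from each other and from those selected before. Let $\mathcal B_q$ be the resulting family. It is countable, because its members are disjoint and have positive measure. Each ball under consideration meets a member of $\mathcal B_q$ of at least the same radius. By Lemma~\ref{le:triangle}, we deduce:
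\begin{equation}\label{cover}
u_j'(z)>2^q\quad\Longrightarrow\quad d(z,z_B)<4r_B\ \text{ for some }B\in\mathcal B_q\text{ with }r_B\ge2^{-j}.
\end{equation}
The set where $f\le c_02^{q-1}$ contributes at most $c_02^{q-1}\mu(9B)$ to the integral in \eqref{heavy}. Since the balls in $\mathcal B_q$ are disjoint, it follows that
\begin{equation}\label{packing}
\sum_{q\in\Z}4^q\sum_{B\in\mathcal B_q}\mu(9B)\lesssim\sum_{q\in\Z}2^q\int_{\{f>c_02^{q-1}\}}f\,d\mu\lesssim\|f\|^2.
\end{equation}

To each selected ball we attach the function
$$
\psi_B=\int_2^3\chi_{B(z_B,s^2r_B)}\,ds.
$$
It equals $1$ where $d(\cdot,z_B)<4r_B$ and vanishes outside $9B$. By Lemma~\ref{le:triangle} it satisfies $|\psi_B(z)-\psi_B(w)|^2\le d(z,w)/r_B$. Therefore \eqref{moment} gives
$$
D_j(\psi_B)\le\frac2{r_B}\int_{9B}\int_Xd(z,w)L_j(z,w)\,d\mu(w)\,d\mu(z)\lesssim\frac{\kappa\,\mu(9B)}{2^jr_B}.
$$
On the other hand, $\psi_B$ is an average of characteristic functions of balls which lie in $9B$ and have radius at most $9\delta$. So $\E(\psi_B)\le\tau(9\delta)\mu(9B)$ by \eqref{dual}. Together with Lemma~\ref{le:pieces}(i), these two estimates yield
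\begin{equation}\label{bump}
\sum_{j\ge J,\ 2^{-j}\le r_B}\big(\langle\K_j\psi_B,\psi_B\rangle+D_j(\psi_B)\big)\lesssim\kappa\,\mu(9B).
\end{equation}

Apply \eqref{cover} with the $q$ for which $2^q<u_j'(z)\le2^{q+1}$. This gives
$$
4u_j^2\le8v_j^2+32\sum_{q\in\Z}4^q\sum_{B\in\mathcal B_q,\ r_B\ge2^{-j}}\psi_B^2,
$$
and the right-hand side is integrable by \eqref{packing}. Now use Lemma~\ref{le:comparison} for each $j$, and sum over $j\ge J$. By \eqref{far} and \eqref{bump},
$$
\sum_{j\ge J}\langle\K_ju_j,u_j\rangle\lesssim\sum_{j\ge J}D_j(u_j)+\kappa\|f\|^2+\kappa\sum_{q\in\Z}4^q\sum_{B\in\mathcal B_q}\mu(9B).
$$
Lemma~\ref{le:square} and \eqref{packing} complete the proof of \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bounded}]
Chebyshev's inequality shows that (i) implies (ii) with $C=\|\Tm\|$. If (ii) holds and $\|g\|_\HH\le1$, then
$$
\int_B|g|\,d\mu\le\int_0^\infty\min\{\mu(B),Ct^{-2}\}\,dt=2\sqrt{C\mu(B)}.
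$$
Thus $\tau(\infty)\le4C$ by \eqref{dual}, and (iii) holds.

Assume (iii), and take $J=0$ and $\delta=2$. The set $X$ is itself a ball and $\E(X)\ge\mu(X)^2$, so $\mu(X)\le\tau(\infty)$ and $\kappa\lesssim\tau(\infty)$. Proposition~\ref{pr:main} and Lemmas~\ref{le:duality} and~\ref{le:pieces}(i) show that $\Tm$ is bounded, with $\|\Tm\|\lesssim\tau(\infty)$.

It remains to estimate the essential norm. We have $0\le\K\le C\sum_j\K_j$, and each $\K_j$ is compact. Passing to the Calkin algebra and applying Proposition~\ref{pr:main}, we get
$$
\|\Tm\|_e=\|\K\|_e\lesssim\Big\|\sum_{j\ge J}\K_j\Big\|\lesssim\tau(9\delta)+\mu(X)A_J(2^J\delta)^{1-M}.
$$
Let first $J\to\infty$ and then $\delta\to0^+$ to obtain the upper bound.

Conversely, let $B_i$ be balls of positive measure with radii $r_i\to0$. By \eqref{dbasic}, $B_i\subset\{w:|w|>1-r_i\}$, and these sets decrease to the empty set along a subsequence. Hence the unit vectors $\chi_{B_i}/\sqrt{\mu(B_i)}$ tend weakly to zero in $L^2_\mu$. Therefore $\limsup_i\E(B_i)/\mu(B_i)\le\|\K\|_e$, which is the lower bound.
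\end{proof}

\section{Schatten class Toeplitz operators}\label{sec4}

In this section $1<p<\infty$ and $p'=p/(p-1)$, and we require in addition that $M>\beta p'$. For a compact operator $T$, let $n(t;T)$ be the number of its singular values that exceed $t$. We use the following standard facts, for which see \cite{Simon} and, for (iii), \cite{Mc}.

\begin{letterlemma}\label{le:ideals}
Let $1\le p<\infty$, and let $S$, $T$ and $T_j$ be compact operators.
\begin{enumerate}
\item[\rm(i)] $n(2t;S+T)\le n(t;S)+n(t;T)$ and $|T|_p^p=p\int_0^\infty t^{p-1}n(t;T)\,dt$.
\item[\rm(ii)] If $0\le S\le T$, then $|S|_p\le|T|_p$. An increasing sequence of positive operators that is bounded in $\SSS_p$ converges strongly to an operator in $\SSS_p$ obeying the same bound.
\item[\rm(iii)] If $T_j\ge0$, then $\sum_j|T_j|_p^p\le|\sum_jT_j|_p^p$.
\item[\rm(iv)] If $T\ge0$ and $\{e_i\}$ is orthonormal, then $\sum_i\langle Te_i,e_i\rangle^p\le|T|_p^p$.
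\end{enumerate}
\end{letterlemma}

The upper estimate will be deduced from a truncated version for integer exponents.

\begin{lemma}\label{le:integer}
Let $N\ge2$ be an integer, let $E_0,\dots,E_J$ be measurable sets, and put $G=\sum_{j=0}^J\chi_{E_j}\K_j\chi_{E_j}$. Then
$$
\tr G^N\lesssim\sum_{j=0}^JA_j\int_{E_j}m_j^{N-1}\,d\mu,
$$
where the constant may depend on $N$, but not on $J$ or on the sets.
\end{lemma}

\begin{proof}
Let $n=N-1$, $\Lambda_j(z,w)=\chi_{E_j}(z)L_j(z,w)\chi_{E_j}(w)$ and $c_j=A_j\int_{E_j}m_j^n\,d\mu$. The operator with kernel $\Lambda_j$ maps $L^\infty_\mu$ to $L^n_\mu$ with norm at most $(c_j/A_j)^{1/n}$. By symmetry, it maps $L^{n'}_\mu$ to $L^1_\mu$ with the same bound. By the Riesz--Thorin theorem, this bound is also valid from $L^{n/i}_\mu$ to $L^{n/(i+1)}_\mu$ for $0\le i<n$. Applying $n$ such operators in succession to the function $1$ gives
\begin{equation}\label{path}
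\int_{X^N}\prod_{i=1}^n\Lambda_{j_i}(z_i,z_{i+1})\,d\mu(z_1)\cdots d\mu(z_N)\le\prod_{i=1}^n\left(\frac{c_{j_i}}{A_{j_i}}\right)^{1/n}.
\end{equation}

Expanding the trace, we have
$$
\tr G^N\le\sum_{j_1,\dots,j_N}\int_{X^N}\Lambda_{j_1}(z_1,z_2)\cdots\Lambda_{j_N}(z_N,z_1)\,d\mu(z_1)\cdots d\mu(z_N).
$$
By cyclic symmetry we may assume, at the cost of a factor $N$, that $j_N$ is the smallest index. Let $j_*$ and $j^*$ be the least and the greatest of $j_1,\dots,j_n$. Use $\Lambda_{j_N}\le A_{j_N}$ and $\sum_{j_N\le j_*}A_{j_N}\lesssim A_{j_*}$. Then \eqref{path}, \eqref{Aj} and the inequality between the arithmetic and geometric means give
$$
\tr G^N\lesssim\sum_{j_1,\dots,j_n}\prod_{i=1}^n\left(\frac{A_{j_*}}{A_{j_i}}\,c_{j_i}\right)^{1/n}
\lesssim\sum_{j_1,\dots,j_n}2^{-\alpha(j^*-j_*)/n}\sum_{i=1}^nc_{j_i}\lesssim\sum_jc_j,
$$
and the lemma is proved.
\end{proof}

For the lower estimate we need a substitute for a lattice.

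\begin{lemma}\label{le:pack}
For each $r>0$ there is a countable family of disjoint measurable sets $E_i$, each contained in a ball of radius $4r$, such that
$$
\int_X\mu(B(z,r))^{p-1}\,d\mu(z)\le2^p\sum_i\mu(E_i)^p.
$$
\end{lemma}

\begin{proof}
Let $h(z)=\mu(B(z,r))$. Choose successively points
$$
z_i\in Y_i=\{h>0\}\setminus\bigcup_{k<i}B(z_k,4r)\quad\text{with}\quad h(z_i)\ge\frac12\sup_{Y_i}h,
$$
and stop if $Y_i$ is empty. The balls $B(z_i,r)$ are disjoint by Lemma~\ref{le:triangle}. So if the process does not stop, then $h(z_i)\to0$, and no point belongs to every $Y_i$. In either case the sets $G_i=Y_i\cap B(z_i,4r)$ form a partition of $\{h>0\}$. Therefore
$$
\int_Xh^{p-1}\,d\mu\le2^{p-1}\sum_i\mu(G_i)h(z_i)^{p-1}\le2^{p-1}\sum_i\big(\mu(G_i)^p+\mu(B(z_i,r))^p\big).
$$
One of the families $\{G_i\}$ and $\{B(z_i,r)\}$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:schatten}]
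Write $x_l(z)=A_l^{p'}\mu(B(z,2^{-l}))$ for $l\ge-1$. By monotonicity and \eqref{Aj},
\begin{equation}\label{discrete}
W_p(\mu)\asymp\sum_{l\ge-1}\int_Xx_l^{p-1}\,d\mu.
\end{equation}
By Lemmas~\ref{le:duality}, \ref{le:pieces}(i) and \ref{le:ideals}(ii), we may replace $\Tm$ by $\sum_j\K_j$.

Assume first that $W_p(\mu)<\infty$. Lemma~\ref{le:pieces}(ii) and \eqref{Aj} give
$$
A_j^{\frac1{p-1}}m_j(z)\lesssim\sum_{l=-1}^j2^{-(M-\beta p')(j-l)}x_l(z).
$$
Convolution with a decaying geometric sequence is bounded on $\ell^s$ for every $s>0$. Hence
\begin{equation}\label{tails}
\sum_{j\ge0}A_j\int_Xm_j^{p-1}\,d\mu\lesssim W_p(\mu).
\end{equation}

Fix $J$ and an integer $N>p$. Define $\Theta f=(\K_j^{1/2}f)_{j=0}^J$, so that $\Theta^\star\Theta=\sum_{j\le J}\K_j$. Given $t>0$, let $E_j=\{m_j\le t\}$, and write $\Theta=\Theta_1+\Theta_2$, where $\Theta_1f=(\K_j^{1/2}(\chi_{E_j}f))_{j=0}^J$. Lemmas~\ref{le:ideals}(i), \ref{le:integer} and \ref{le:pieces}(i) yield
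\begin{equation*}
\begin{split}
n(4t;\Theta^\star\Theta)&\le n(\sqrt t;\Theta_1)+n(\sqrt t;\Theta_2)
\le t^{-N}\tr(\Theta_1^\star\Theta_1)^N+t^{-1}\tr(\Theta_2^\star\Theta_2)\\
&\lesssim\sum_{j\ge0}A_j\left(t^{-N}\int_{\{m_j\le t\}}m_j^{N-1}\,d\mu+t^{-1}\mu(\{m_j>t\})\right).
\end{split}
\end{equation*}
Multiply by $t^{p-1}$ and integrate over $t>0$. Since $1<p<N$, Fubini's theorem and \eqref{tails} give
$$
\Big|\sum_{j\le J}\K_j\Big|_p^p\lesssim\sum_{j\ge0}A_j\int_Xm_j^{p-1}\,d\mu\lesssim W_p(\mu).
$$
Letting $J\to\infty$, we conclude that $\Tm\in\SSS_p(\HH)$ and $|\Tm|_p^p\lesssim W_p(\mu)$.

Conversely, assume that $\Tm\in\SSS_p(\HH)$. Fix $j_0$ with $2^{4-j_0}\le c_1$. For $j\ge0$, let $\{E_i\}$ be given by Lemma~\ref{le:pack} with $r=2^{-j-j_0}$, and discard the sets of measure zero. On $E_i\times E_i$ we have $d<16r\le c_12^{-j}$. So the orthonormal functions $e_i=\chi_{E_i}/\sqrt{\mu(E_i)}$ satisfy $\langle\K_je_i,e_i\rangle\ge A_j\mu(E_i)/2$, by Lemma~\ref{le:pieces}(iii). Lemma~\ref{le:ideals}(iv) now gives
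$$
\int_Xx_{j+j_0}^{p-1}\,d\mu\lesssim A_j^p\sum_i\mu(E_i)^p\lesssim|\K_j|_p^p.
$$
By Lemma~\ref{le:ideals}(iii), the sum of these terms over $j$ is $\lesssim|\Tm|_p^p$. The remaining terms of \eqref{discrete}, those with $l<j_0$, are $\lesssim\mu(X)^p\le\|\Tm\|^p$. Thus $W_p(\mu)\lesssim|\Tm|_p^p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:berezin}]
Denote the double integral in the statement by $\mathcal I$. By Theorem~\ref{th:schatten} it suffices to show that $\mathcal I\asymp W_p(\mu)$. Let $0<t<(1+|z|)/2$ and $r=1-t$. Then $r\le1-t^2|z|^2\le6r$, so $K(tz,tz)\asymp A(r)=F(t)$.

We have $|1-t\langle z,w\rangle|\ge(r+d(z,w))/3$. If $2^{-j-1}<r\le2^{-j}$, then \eqref{pointwise} implies
$$
\wT(tz)\lesssim\frac1{A_j}\sum_{l=-1}^jA_l^2\,\mu(B(z,2^{-l})).
$$
With $x_l$ as in the previous proof, this reads
$$
A_j^{\frac1{p-1}}\wT(tz)\lesssim\sum_{l=-1}^j\left(\frac{A_l}{A_j}\right)^{\frac{p-2}{p-1}}x_l(z).
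$$
Since $p>2$, the coefficients decay geometrically in $j-l$ by \eqref{Aj}. Raise to the power $p-1$, sum over $j$ and integrate in $z$. By \eqref{discrete}, we get $\mathcal I\lesssim W_p(\mu)$.

For the converse, convexity gives $F'(t)\le2A(r/2)/r\lesssim F(t)/r$. Hence there is $c\in(0,1)$ such that
$$
|F(t\langle z,w\rangle)-F(t)|\le d(z,w)F'(t)\le\tfrac12F(t),\quad w\in B(z,cr).
$$
It follows that $\wT(tz)\gtrsim A(r)\mu(B(z,cr))$. Moreover, if $0<r<1$ and $B(z,cr)$ is not empty, then $1-r<|z|$ by \eqref{dbasic}, so $t=1-r$ does lie in the range of integration. Thus $\mathcal I$ dominates the part of $W_p(\mu)$ coming from radii less than $c$.

The rest of $W_p(\mu)$ is $\lesssim\mu(X)^p$. There is a constant $t_0\in(0,\frac12)$ such that $|F(t\zeta)|\ge\frac12$ for all $\zeta\in\D$ and $t\le t_0$. So $\wT(tz)\gtrsim\mu(X)$ for such $t$, and $\mu(X)^p\lesssim\mathcal I$. This finishes the proof.
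\end{proof}

We end the section by checking \eqref{pointwise} for the kernel of $A^2_\omega$ with $\omega\in\DD$; the constants now depend on $\omega$. For $y\ge1$ and $m\ge1$,
$$
\left|\frac{d^m}{dy^m}\omega_y\right|=\int_0^1r^y\Big(\log\frac1r\Big)^m\omega(r)\,dr\lesssim y^{-m}\omega_{y/2}\lesssim y^{-m}\omega_y.
$$
Hence $a(x)=1/(2\omega_{2x+1})$ satisfies $|a^{(m)}(x)|\lesssim a(x)(1+x)^{-m}$ for $m\le M$. A smooth dyadic partition of unity in $k$ splits $F$ into polynomials $F_j$ with $|F_j|\lesssim A_j$ in $\D$. The polynomial $(1-\zeta)^MF_j(\zeta)$ has $O(2^j)$ non-zero coefficients, each of modulus $\lesssim a_{2^j}2^{-jM}$. Therefore
$$
|F(\zeta)|\lesssim\sum_{j\ge0}A_j(1+2^j|1-\zeta|)^{-M}\lesssim A(|1-\zeta|),
$$
by \eqref{Aj}.

\section{Complete Pick spaces and Dirichlet type spaces}\label{sec5}

It remains to derive the two corollaries.

\begin{proof}[Proof of Corollary~\ref{co:pick}]
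Here $a_k=1$ for all $k$, so the constants in \eqref{regular} are absolute. Moreover $|K|=1/d$, and thus $B_t(z)=B(z,1/t)$. The first estimate follows from Theorem~\ref{th:bounded} once we know that
\begin{equation}\label{realpart}
\E(B)=\int_B\int_B\Real K\,d\mu\,d\mu,
\end{equation}
where the integrand is positive and both sides may be infinite.

By Abel summation, $\E(B)$ is the limit as $t\to1^-$ of the integral of the positive function $\Real(1-t\langle z,w\rangle)^{-1}$ over $B\times B$. So Fatou's lemma gives the inequality $\ge$ in \eqref{realpart}. For $R<1$, the identity \eqref{realpart} holds for $B^R=B\cap\{|z|\le R\}$, because the series of $K$ converges uniformly there. Each term of \eqref{energy} is continuous on $L^1_\mu$, so $\E(B)\le\liminf_{R\to1^-}\E(B^R)$. This gives the inequality $\le$.

For the second estimate, note that $A(r)\asymp1/r$ on $(0,4)$, and substitute $t=1/r$ in Theorem~\ref{th:schatten}. This yields the stated integral with $t$ restricted to $(\frac14,\infty)$. Since $B_t(z)=X$ for $t\le\frac12$, the range $t<\frac14$ contributes at most as much as the range $\frac14<t<\frac12$.
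\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:dirichlet}]
Each of the conditions forces $\mu$ to be finite, so we assume this. Let $d(z,w)=|1-z\overline w|$, and put
$$
Q(r)=\int_\D\mu(B(z,r))^{p-1}\,d\mu(z),\qquad\Sigma_j=\sum_{|I|=2^{-j}}\mu(S(I))^p.
$$
There are absolute constants $C,c>0$ with the following properties.\begin{itemize}
\item $d<C|I|$ on $S(I)\times S(I)$.
\item If $B(z,c2^{-j})$ is not empty, then $z\in S(I)$ for some dyadic arc with $|I|=2^{-j}$, and the ball lies in the union of $S(I)$ and its two neighbours.
\end{itemize}
Hence
\begin{equation}\label{dyadic}
Q(c2^{-j})\lesssim\Sigma_j\le Q(C2^{-j}),\quad j\ge0.
\end{equation}
Also $Q(r)\le\mu(\D)^p=\Sigma_0$ for all $r$, so finitely many scales never matter.

If $s>0$, the kernel of $\mathcal D_s$ has coefficients $a_k\asymp(k+1)^{s-1}$. It is therefore regular, with $A(r)\asymp r^{-s}$ on $(0,4)$. Theorem~\ref{th:schatten} and \eqref{dyadic} give $|\Tm|_p^p\asymp\sum_j2^{jsp}\Sigma_j$.

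If $s=0$, we use the equivalent norm given by $\sum_k(k+1)|\widehat f(k)|^2$. This changes the singular values of $Id$ by bounded factors only. The kernel is then
$$
K(z,w)=\frac1{z\overline w}\log\frac1{1-z\overline w},
$$
which is a normalized complete Pick kernel~\cite{AMbook}, and $|K|\asymp\log(4/d)$. By Corollary~\ref{co:pick} and \eqref{dyadic},
$$
|\Tm|_p^p\asymp\int_0^\infty t^{p-1}Q(4e^{-t})\,dt\asymp\sum_{j\ge0}(j+1)^{p-1}\Sigma_j.
$$

Finally, $\|T_g(f)\|_{\mathcal D_s}=\|f\|_{L^2_\mu}$ for $d\mu=|g'(z)|^2(1-|z|^2)^s\,dA(z)$. Hence $T_g^\star T_g=\Tm$, and the last assertion follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} J. Agler and J. E. McCarthy, Complete Nevanlinna--Pick kernels, J. Funct. Anal. 175 (2000), 111--124.

\bibitem{AMbook} J. Agler and J. E. McCarthy, Pick Interpolation and Hilbert Function Spaces, Amer. Math. Soc., Providence, 2002.

\bibitem{AHMR} A. Aleman, M. Hartz, J. E. McCarthy and S. Richter, Interpolating sequences in spaces with the complete Pick property, Int. Math. Res. Not. IMRN (2019), 3832--3854.

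\bibitem{ARS02} N. Arcozzi, R. Rochberg and E. Sawyer, Carleson measures for analytic Besov spaces, Rev. Mat. Iberoamericana 18 (2002), 443--510.

\bibitem{ARS08} N. Arcozzi, R. Rochberg and E. Sawyer, Carleson measures for the Drury--Arveson Hardy space and other Besov--Sobolev spaces on complex balls, Adv. Math. 218 (2008), 1107--1180.

\bibitem{CJ} M. Christ and J.-L. Journ\'e, Polynomial growth estimates for multilinear singular integral operators, Acta Math. 159 (1987), 51--80.

\bibitem{Cw} M. Cwikel, Weak type estimates for singular values and the number of bound states of Schr\"odinger operators, Ann. of Math. 106 (1977), 93--100.

\bibitem{DGWW} Y. Duan, K. Guo, S. Wang and Z. Wang, Toeplitz operators on weighted Bergman spaces induced by a class of radial weights, arXiv:2002.06771.

\bibitem{HM} T. Hyt\"onen and H. Martikainen, Non-homogeneous $Tb$ theorem and random dyadic cubes on metric measure spaces, J. Geom. Anal. 22 (2012), 1071--1107.

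\bibitem{JW} S. Janson and T. H. Wolff, Schatten classes and commutators of singular integral operators, Ark. Mat. 20 (1982), 301--310.

\bibitem{KS} R. Kerman and E. Sawyer, Carleson measures and multipliers of Dirichlet-type spaces, Trans. Amer. Math. Soc. 309 (1988), 87--98.

\bibitem{LLW} M. Li, J. Long and L. Wang, Small exponent Schatten class Toeplitz operators on convex domains of finite type, arXiv:2609.22908.

\bibitem{Lu} D. H. Luecking, Trace ideal criteria for Toeplitz operators, J. Funct. Anal. 73 (1987), 345--368.

\bibitem{Mc} C. A. McCarthy, $c_p$, Israel J. Math. 5 (1967), 249--271.

\bibitem{NTV} F. Nazarov, S. Treil and A. Volberg, Weak type estimates and Cotlar inequalities for Calder\'on--Zygmund operators on nonhomogeneous spaces, Int. Math. Res. Not. (1998), 463--487.

\bibitem{PP} J. Pau and J. \'A. Pel\'aez, Schatten classes of integration operators on Dirichlet spaces, J. Anal. Math. 120 (2013), 255--289.

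\bibitem{PR} J. \'A. Pel\'aez and J. R\"atty\"a, Trace class criteria for Toeplitz and composition operators on small Bergman spaces, Adv. Math. 293 (2016), 606--643.

\bibitem{PRS} J. \'A. Pel\'aez, J. R\"atty\"a and K. Sierra, Berezin transform and Toeplitz operators on weighted Bergman spaces induced by regular weights, J. Geom. Anal. 28 (2018), 656--687.

\bibitem{Rudin} W. Rudin, Function Theory in the Unit Ball of $\C^n$, Springer, New York, 1980.

\bibitem{Russo} B. Russo, On the Hausdorff--Young theorem for integral operators, Pacific J. Math. 68 (1977), 241--253.

\bibitem{Sh} S. Shimorin, Complete Nevanlinna--Pick property of Dirichlet-type spaces, J. Funct. Anal. 191 (2002), 276--296.

\bibitem{Simon} B. Simon, Trace Ideals and Their Applications, 2nd ed., Amer. Math. Soc., Providence, 2005.

\bibitem{St} D. A. Stegenga, Multipliers of the Dirichlet space, Illinois J. Math. 24 (1980), 113--139.

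\bibitem{Tc} E. Tchoundja, Carleson measures for the generalized Bergman spaces via a $T(1)$-type theorem, Ark. Mat. 46 (2008), 377--406.

\bibitem{VW} A. Volberg and B. D. Wick, Bergman-type singular integral operators and the characterization of Carleson measures for Besov--Sobolev spaces on the complex ball, Amer. J. Math. 134 (2012), 949--992.

\end{thebibliography}

\end{document}
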